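\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem*{exam}{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\renewcommand{\bar}{\overline}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\CB}{\mathbf{C}}
\newcommand{\ZB}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Tensor product growth in arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

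\begin{abstract}
For a character $\chi$ of a finite group $G$, write $|\chi|$ for the sum of $\theta(1)^2$ over its distinct irreducible constituents $\theta$. Larsen, Shalev and Tiep proved power growth of $|\chi|$ under tensor squaring for quasisimple groups of Lie type. We prove a growth theorem for all characters of all finite groups. If $|\chi^2|\le K|\chi|$, then $G$ has normal subgroups $N\le L$ with $L/N$ nilpotent such that, up to a factor $K^C$, the character $\chi$ is trivial on $N$ and induced from $L$. The constant $C$ is absolute.

We deduce this from a second theorem: normal subsets of finite groups satisfy the Helfgott--Lindenstrauss conjecture with polynomial bounds. Such bounds are known to fail for general approximate groups. If the abelian composition factors of $G$ have bounded order, then $L/N$ can be taken abelian in both results.
\end{abstract}

\maketitle

\section{Introduction}

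By the Product Theorem \cite{BGT1,PS}, a generating set of a finite simple group of Lie type of bounded rank grows by a fixed power under tripling, until it fills the group. In an arbitrary group one asks instead what can prevent growth. The Helfgott--Lindenstrauss conjecture, proved in qualitative form by Breuillard, Green and Tao \cite{BGT2}, says that the only obstructions are subgroups and nilpotent sections. To obtain power growth from such a statement one needs its bounds to be polynomial in the growth constant. Polynomial bounds hold in linear groups of bounded dimension, by work of Eberhard, Murphy, Pyber and Szab\'o \cite{EMPS}. They are false in general, by examples of Breuillard--Tointon and Eberhard \cite[\S3.1]{EMPS}. For recent quantitative forms of the general theorem, including quasi-polynomial bounds, see \cite{Q1,Q2}.

Larsen, Shalev and Tiep \cite{LST} began a parallel theory for tensor products. For a non-zero complex character $\chi$ of a finite group $G$, put
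$$|\chi|=\sum_\theta\theta(1)^2,$$
where $\theta$ runs over the distinct irreducible constituents of $\chi$. They showed that if $G$ is quasisimple of Lie type and $|\chi|\le|G|^{1-\delta}$, then $|\chi^2|\ge|\chi|^{1+\epsilon(\delta)}$, provided that $\chi$ is irreducible or that the rank of $G$ is large. They left open the case of alternating groups, and that of reducible characters in bounded rank.

In this paper we treat all characters of all finite groups, with polynomial bounds. If $N\lhd G$, let $\chi_N$ be the restriction of $\chi$ to $N$. Clifford's theorem gives
$$|\chi|\le |\mathrm{Ind}_N^G\chi_N|=|G:N|\cdot|\chi_N|.$$
The ratio of the two sides measures how far $\chi$ is from being induced from $N$, while $|\chi_N|$ measures how far $N$ is from acting by scalars. Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $\epsilon>0$ with the following property. For every finite group $G$ and every character $\chi$ of $G$, there are normal subgroups $N\le L$ of $G$ such that $L/N$ is nilpotent and
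$$\min\bigl(|\chi^2|,|\chi\bar\chi|\bigr)\ge|\chi|\cdot\Bigl(|\chi_N|\cdot\frac{|\mathrm{Ind}_L^G\chi_L|}{|\chi|}\Bigr)^{\epsilon}.$$
\end{thm}

Thus $|\chi^2|\le K|\chi|$ forces $|\chi_N|\le K^{1/\epsilon}$ and $|\mathrm{Ind}_L^G\chi_L|\le K^{1/\epsilon}|\chi|$. The section $L/N$ cannot be left out.

\begin{exam}
Let $\Lambda$ be a $G$-invariant set of linear characters of $L\lhd G$, and let $\chi$ be induced from their sum. Then $|\chi|=|G:L||\Lambda|$ and $|\chi^2|\le|G:L||\Lambda\Lambda|$. For instance, $\Lambda$ may be an interval in the dual of a group of prime order. Or take $G=C_p\wr \mathsf S_n$ with $p>n$, $L=C_p^n$, and let $\Lambda$ be the orbit of $(1,2,\ldots,n)$. This gives an irreducible character with $|\chi|=(n!)^2$ and $|\chi^2|\le(2e)^n|\chi|=|\chi|^{1+o(1)}$.
\end{exam}

Growth of normal (that is, conjugation-invariant) subsets of finite \emph{simple} groups has been studied at length; see \cite{LS,Sh,GPSS,LSS}. We derive Theorem~\ref{main} from the following result on normal subsets of arbitrary finite groups.

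\begin{thm}\label{sets}
There is an absolute constant $C$ with the following property. Let $A$ be a non-empty normal subset of a finite group $G$ with $|A^2|\le K|A|$. Then there are normal subgroups $N\le L$ of $G$ such that $L/N$ is nilpotent, $A$ is covered by at most $K^C$ cosets of $L$, and $|AN|\le K^C|A|$.
\end{thm}

Theorems \ref{main} and \ref{sets} say nothing when $G$ itself is nilpotent. The next result covers, among others, all finite $2$-groups, with no restriction on exponent or class.

\begin{thm}\label{abelian}
Suppose that every abelian composition factor of $G$ has order at most $p_0$. Then Theorems \ref{main} and \ref{sets} hold with $L/N$ abelian, and with $\epsilon$ and $C$ depending only on $p_0$.
\end{thm}

When there are no abelian composition factors, Theorem~\ref{main} determines the growth of every character, up to a constant factor in the exponent.

\begin{cor}\label{noab}
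Suppose that $G$ has no abelian composition factor, and let $\Delta(\chi)$ be the minimum of $|G:N||\chi_N|^2/|\chi|$ over $N\lhd G$. Then
$$\Delta(\chi)^\epsilon\le|\chi^2|/|\chi|\le\Delta(\chi).$$
In particular, if $G$ is any non-abelian finite simple group, $\delta>0$, and $\chi$ is any character with $|\chi|\le|G|^{1-\delta}$, then $|\chi^2|\ge|\chi|^{1+\delta\epsilon}$. The same statements hold for $\chi\bar\chi$.
\end{cor}

The last assertion extends the power growth theorems of \cite{LST} to the two open cases mentioned above. We do not know whether the restriction in Theorem~\ref{abelian} is needed.

\begin{question}
Can $L/N$ be taken abelian in Theorems \ref{main} and \ref{sets} for all finite groups, with absolute constants?
\end{question}

To prove Theorem~\ref{sets} we regard a random element $X$ of $A$ as noise. We choose $L$ so that, for an unknown $g\in L$, a bounded number of noisy observations $gX_i$ cannot reliably locate $g$ modulo any proper subgroup of $L$. This forces the noise to act with large support on all non-central chief factors of $L$. We then show, along a normal series of the nilpotent residual $N$ of $L$, that multiplying a bounded number of copies of the noise removes a fixed proportion of the entropy it lacks on each factor. These gains add up exactly, so the length of the series plays no role.

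The use of entropy follows Kaimanovich--Vershik \cite{KV}, Tao \cite{Ta} and Gowers--Green--Manners--Tao \cite{GGMT}; the main theorem of \cite{GGMT} is needed only for Theorem~\ref{abelian}. Repeated observation and repeated multiplication are the two operations of Ar{\i}kan's channel polarization \cite{Ar}, which Nasser and Telatar \cite{NT} related to normal subgroups. The factors of our series are the quasi-minimal normal subgroups of Nikolov and Segal \cite{NS}. The classification of finite simple groups enters in Theorem~\ref{cfsg} and Lemma~\ref{almost}.

The paper is organized as follows. Section 2 collects the tools. In Section 3 we deduce Theorem~\ref{main} and Corollary~\ref{noab} from Theorem~\ref{sets}. Section 4 constructs $L$ and studies the noise on it, and Section 5 deals with $N$. Theorems \ref{sets} and \ref{abelian} are proved in Section 6.

\section{Preliminaries}

We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. The last term of the lower central series of $G$ is $\gamma_\infty(G)$. The notation $a\ll b$ means $a\le Cb$ for an absolute constant $C$; a subscript indicates a parameter on which $C$ may depend.

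\begin{lem}\label{plun}
If $A$ is a non-empty normal subset with $|A^2|\le K|A|$, then $|A^{-j}A^k|\le K^{j+k}|A|$ for all $j,k\ge0$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.5]{Pe} there is a non-empty $B\subseteq A$ with $|TBA|\le K|TB|$ for every set $T$. As $A$ commutes with all subsets, $|BA^k|\le K^k|B|$. Now use Ruzsa's inequality $|B||A^{-j}A^k|\le|BA^j||BA^k|$.
\end{proof}

Entropy, mutual information and relative entropy are denoted by $\HH$, $\II$ and $\DD$, with natural logarithms. We use freely the chain rule, the data processing inequality, and the bound $\II(\xi;O_1,\ldots,O_k)\le\sum_i\II(\xi;O_i)$ for variables $O_i$ which are conditionally independent given $\xi$. A \emph{resample} of $\xi$ given $\omega$ is a new variable drawn from the conditional law of $\xi$ given $\omega$, and conditionally independent of all earlier variables. Other new variables are independent of earlier ones unless we say otherwise.

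Let $t$ be a random element of a finite $G$-set, with law $\mu$. For a subgroup $W\le G$, let $w$ be uniform on $W$, let $\mu_W$ be the law of $wt$, and put
$$f_t(W)=\HH(wt)-\HH(t)=\II(w;wt)=\DD(\mu\,\|\,\mu_W).$$
This is also the minimum of $\DD(\mu\,\|\,\nu)$ over all $W$-invariant laws $\nu$, so $f_t$ is increasing in $W$. We write $f_t(W\mid\Xi)$ for the expectation of the same quantity computed from the conditional law of $t$ given $\Xi$. Here $W$ is allowed to be a function of $\Xi$.

\begin{lem}\label{def}
\begin{enumerate}[\rm(i)]
\item If $W_1W_2=W_2W_1$, then $f_t(W_1W_2)+f_t(W_1\cap W_2)\le f_t(W_1)+f_t(W_2)$.
\item If $W$ is a function of $\Xi$, then $0\le f_t(W\mid\Xi,\Xi')-f_t(W\mid\Xi)\le\II(t;\Xi'\mid\Xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $W\le W'$ we have $f_t(W')-f_t(W)=\DD(\mu_W\|\mu_{W'})$. Averaging over $W_2$ gives $\DD(\mu_{W_2}\|\mu_{W_1W_2})\le\DD(\mu_{W_1\cap W_2}\|\mu_{W_1})$, which is (i). The difference in (ii) equals $\II(t;\Xi'\mid\Xi)-\II(wt;\Xi'\mid\Xi)$.
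\end{proof}

The next lemma is a form of Shearer's inequality, proved by a Harder--Narasimhan argument.

\begin{lem}\label{HN}
Let $G$ act on $V$, which is either a finite abelian group or a finite set. Consider the lattice of subgroups of $V$ with $\rho(W)=\log|W|$, respectively the lattice of subsets with $\rho(W)=|W|$. Let $f$ be a $G$-invariant, increasing, submodular function on this lattice which vanishes at its least element. Let $E$ be a random element of the lattice such that
$$\EE\bigl(\rho(E\vee W)-\rho(W)\bigr)\ge c\bigl(\rho(V)-\rho(W)\bigr)$$
for every $G$-invariant $W$. Then $\EE f(E)\ge cf(V)$.
\end{lem}

For a transitive $G$-set the hypothesis just says that $\EE|E|\ge c|V|$.

\begin{proof}
Let $W_0$ be the least element and $s_0=0$. Given an invariant $W_{i-1}\ne V$, let $s_i$ be the largest number for which
$$f(W)-f(W_{i-1})-s_i\bigl(\rho(W)-\rho(W_{i-1})\bigr)\ge0\quad\text{for all }W\supseteq W_{i-1}.$$
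The left side is submodular, so its zeros are closed under joins. The largest zero $W_i$ is invariant and properly contains $W_{i-1}$. We get a chain ending at $V$, with $s_0\le s_1\le s_2\le\cdots$. By submodularity,
\begin{align*}
f(E\cap W_i)-f(E\cap W_{i-1})&\ge f\bigl((E\cap W_i)\vee W_{i-1}\bigr)-f(W_{i-1})\\
&\ge s_i\bigl(\rho(E\cap W_i)-\rho(E\cap W_{i-1})\bigr).
\end{align*}
Summation by parts gives
$$f(E)\ge\sum_i(s_i-s_{i-1})\bigl(\rho(E\vee W_{i-1})-\rho(W_{i-1})\bigr),$$
with equality when $E=V$. Now take expectations.
\end{proof}

The following lemma is used only for Theorem~\ref{abelian}.

\begin{lem}\label{pfr}
For each prime $p$ there is a constant $C_p$ with the following property. Let $z$ be a random element of a finite $\F_p$-space $V$, let $\omega$ be a random variable on the same probability space, and let $(z',\omega')$ be an independent copy of $(z,\omega)$. Suppose that $\HH(z\pm z'\mid\omega,\omega')\le\HH(z\mid\omega)+\delta$ for one choice of sign. Then there is a subspace $W$ such that
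$$\HH(z\bmod W\mid\omega)\le C_p\delta,\qquad\log|W|\le\HH(z\mid\omega)+C_p\delta.$$
\end{lem}

\begin{proof}
For independent $x,y$ let $d[x;y]=\HH(x-y)-\frac12\HH(x)-\frac12\HH(y)$. This distance satisfies the triangle inequality. By \cite[Theorem 1.3]{GGMT}, for any $x,y$ in $V$ there is a subspace $W$ with $d[y;w]\ll p^3d[x;y]$, where $w$ is uniform on $W$.

Let $z_\omega$ have the conditional law of $z$. We can fix $\omega'$ so that $y=\mp z_{\omega'}$ satisfies $\EE_\omega d[z_\omega;y]\le\delta$. Hence $d[y;w]\ll p^3\delta$ for some $W$, and $\EE_\omega d[z_\omega;w]\ll p^3\delta$. Finally, $2d[x;w]=2\HH(x\bmod W)+\log|W|-\HH(x)$ is at least $\HH(x\bmod W)$ and at least $\log|W|-\HH(x)$.
\end{proof}

We need the following known results.

\begin{theor}\label{cfsg}
There are absolute constants $b\ge1$ and $0<c\le1$ such that the following hold for every non-abelian finite simple group $S$.
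\begin{enumerate}[\rm(i)]
\item $S$ is generated by two elements \cite{AG}.
\item Every element of a perfect central extension of $S$ is a product of at most $b$ commutators \cite{LOST}.
\item If $T$ is a normal subset of $S$ with $|T|>1$, then $T^j=S$ for all $j\ge b\log|S|/\log|T|$ \cite{LS}.
\item If $S$ is of Lie type, then $|\theta(x)|\le\theta(1)^{1-c\log|x^S|/\log|S|}$ for all $\theta\in\Irr(S)$ and $x\in S$ \cite[Theorem A]{LT}.
\item If $S$ is of Lie type, with class number $k(S)$, and $m$ is the least index of a proper subgroup of $S$, then $k(S)|\mathrm{Out}(S)|\le m^b$.
\end{enumerate}
\end{theor}

For (v), let $S$ have rank $n$ over $\F_q$. Then $k(S)\le27.2q^n$ by \cite{FG} and $\log|\mathrm{Out}(S)|\ll n\log q$, while $\log m\gg n\log q$ by \cite{LaSe}.

\section{Proofs of Theorem \ref{main} and Corollary \ref{noab}}

In this section we assume Theorem~\ref{sets}. Let $\cF(\chi)$ be the space of functions on $G$ spanned by the matrix coefficients of a representation affording $\chi$. It has dimension $|\chi|$ and is invariant under translation on either side. The space $\cF(\chi\psi)$ is spanned by the pointwise products of elements of $\cF(\chi)$ and $\cF(\psi)$. Every $h\in\cF(\psi)$ satisfies $h(1)=\langle h,\sum\theta(1)\theta\rangle$, where $\theta$ runs over the distinct constituents of $\psi$. Hence
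\begin{equation}\label{repr}
\sum_{x\in G}|h(x)|^2\ge\frac{|G|}{|\psi|}\,|h(1)|^2.
\end{equation}

Fix $\chi$, let $\theta$ run over its distinct constituents, and set
$$K=\frac{\min(|\chi^2|,|\chi\bar\chi|)}{|\chi|},\qquad\phi=\frac1{|\chi|}\sum_\theta\theta(1)\theta,\qquad F(x)=|\phi(x)|^2,\qquad n=\frac{|G|}{|\chi|}.$$
Then $0\le F\le F(1)=1$, $F(x^{-1})=F(x)$ and $\sum_xF(x)=n$. Consider the normal subset
$$A=\{x\in G: F(x)\ge1/(2K)\}.$$

\begin{lem}\label{dual}
We have $|A|\ge n/(2K)$ and $|A^2|\le8K^4|A|$.
\end{lem}

\begin{proof}
For $g,g'\in G$, the functions $x\mapsto\phi(gx)\phi(g'^{-1}x)$ and $x\mapsto\phi(gx)\bar{\phi(g'^{-1}x)}$ lie in $\cF(\chi^2)$ and $\cF(\chi\bar\chi)$ respectively. By \eqref{repr},
\begin{equation}\label{conv}
(F*F)(gg')=\sum_xF(gx)F(x^{-1}g')\ge\frac nKF(g)F(g').
\end{equation}
In particular $\sum F^2\ge n/K$. The elements outside $A$ contribute at most $n/(2K)$ to this sum, so $|A|\ge n/(2K)$. By \eqref{conv} we also have $F*F\ge n/(4K^3)$ on $A^2$. Since $\sum F*F=n^2$, it follows that $|A^2|\le4K^3n$.
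\end{proof}

\begin{lem}\label{back}
Let $M\lhd G$.
\begin{enumerate}[\rm(i)]
\item $|\chi\psi|\ge|\chi_M|\cdot|\psi|/|\psi_M|$ for every character $\psi$ of $G$.
\item $|\chi_M|\cdot|A\cap gM|\le2K^2|M|$ for every $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Enumerate the cosets of $M$. For a space $V$ of functions on $G$, let $V_i$ consist of the restrictions to the $i$th coset of those functions in $V$ which vanish on all earlier cosets. Then $\dim V=\sum_i\dim V_i$. Since $\dim\cF(\psi)_i\le|\psi_M|$, at least $|\psi|/|\psi_M|$ of the spaces $\cF(\psi)_i$ are non-zero. Each of these is $M$-invariant, so it contains a function without zeros on its coset. Multiplying that function by $\cF(\chi)$ gives $\dim\cF(\chi\psi)_i\ge|\chi_M|$.

(ii) As $F$ is a non-negative combination of irreducible characters, $\sum_{gM}F\le\sum_MF$. Group the distinct constituents of $\chi$ according to the $G$-orbit on $\Irr(M)$ lying under them, and let $\psi_1,\psi_2,\ldots$ be the resulting sums. With $w_j=|\psi_j|/|\chi|$, Clifford's theorem gives
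$$\frac1{|M|}\sum_MF=\sum_j\frac{w_j^2}{|(\psi_j)_M|}\le\max_j\frac{|\psi_j|}{|\chi|\cdot|(\psi_j)_M|}\le\frac K{|\chi_M|}.$$
The last step is (i), applied to $\psi_j$ and to $\bar\psi_j$. The claim follows because $F\ge1/(2K)$ on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $K\ge4/3$, so that $K_1=8K^4\le K^{12}$. Apply Theorem~\ref{sets} to $A$, with constant $K_1$. Some coset of $N$ contains at least $K_1^{-C}|N|$ elements of $A$, and some coset of $L$ contains at least $K_1^{-C}n/(2K)$. By Lemma~\ref{back}(ii),
$$|\chi_N|\le2K^2K_1^C,\qquad\frac{|G:L||\chi_L|}{|\chi|}\le4K^3K_1^C.$$
Both are bounded by a fixed power of $K$, as required.

Now let $K<4/3$, and choose $\psi\in\{\chi^2,\chi\bar\chi\}$ with $|\psi|=K|\chi|$. The functions $h$ with $h\cF(\psi)\subseteq\cF(\psi)$ form a unital algebra invariant under all translations, hence the algebra of functions on $G/N$ for some $N\lhd G$. Kneser's theorem for pointwise products \cite[Theorem 3.3]{MZ} states that $\dim VV'\ge\dim V+\dim V'-\dim\{h:hVV'\subseteq VV'\}$. Thus $|G:N|\ge(2-K)|\chi|$. Also $\cF(\psi)$ is the direct sum of its restrictions to the cosets of $N$, so
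$$K|\chi|=|G:N||\psi_N|\ge|G:N||\chi_N|.$$
It follows that $|\chi_N|\le K/(2-K)<2$. Hence $|\chi_N|=1$ and $|G:N|\le K|\chi|$, and we take $L=N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noab}]
Here $L=N$ in Theorem~\ref{main}, which gives the lower bound. The upper bound follows from $|\chi^2|\le|G:N||(\chi_N)^2|\le|G:N||\chi_N|^2$, and similarly for $\chi\bar\chi$. If $G$ is simple and $|\chi|\le|G|^{1-\delta}$, then $\Delta(\chi)=\min(|\chi|,|G|/|\chi|)\ge|\chi|^\delta$.
\end{proof}

\section{Diffuse random variables}

Call a random element $X$ of $G$ \emph{normal} if its law is conjugation-invariant, and let $X_1,X_2,\ldots$ be independent copies of $X$. If $g$ is uniform on a subgroup $L$, we call $gX_1,gX_2,\ldots$ \emph{observations} of $g$ with noise $X$. Given $g$, they have the same law as $X_1g,X_2g,\ldots$, so we may use either form. A \emph{guess} is a function of the observations and of auxiliary independent randomness. Put $\eta_0=10^{-3}$.

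We say that $X$ is \emph{$k$-diffuse on $L$} if, for every proper subgroup $H<L$, every guess at $gH$ from $k$ observations is wrong with probability at least $\eta_0$. We say that $X$ is \emph{thick on $L$} if
$$\HH(gH\mid gX_1,gX_2)\ge\tfrac13\log|L:H|$$
whenever $H\lhd L$ and $L/H$ is elementary abelian. Thickness is needed only for Theorem~\ref{abelian}. When $L=G$, both properties pass to quotients of $G$.

For $g$ uniform on $L$, set $e_j(L)=\HH(g\mid gX_1,\ldots,gX_j)$. If $H\le L$, the chain rule gives
$$e_j(L/H):=\HH(gH\mid gX_1,\ldots,gX_j)=e_j(L)-e_j(H).$$
If $L\lhd G$, then $e_1(L)=\HH(X\mid XL)$, so $e_1(G)-e_1(L)$ is the entropy $\HH(XL)$ of the coset $XL$.

\begin{prop}\label{top}
Let $X$ be a normal random element of $G$, let $k\ge1$ and $0<\tau\le1/2$, and put $n=3k+1$. There is $L\lhd G$ such that $X$ is $k$-diffuse on $L$ and
$$\HH(XL)\le\tau^{-1}\bigl(e_1(G)-e_n(G)\bigr).$$
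If $\tau C_p\le1/2$ for each prime $p$ which is the order of a composition factor of $G$, then $X$ is also thick on $L$.
\end{prop}

\begin{proof}
Among the normal subgroups maximizing $e_n(L)-(1-\tau)e_1(L)$, choose $L$ minimal. Comparison with $G$ gives $\tau e_1(L)\ge e_n(G)-(1-\tau)e_1(G)$, which is the stated bound. By minimality,
\begin{equation}\label{min}
e_n(L/L_1)>(1-\tau)e_1(L/L_1)\quad\text{whenever }L_1\lhd G,\ L_1<L.
\end{equation}

Suppose that, for some $H<L$, the coset $gH$ can be guessed from $k$ observations with error probability less than $\eta_0$. The same is then true for each $G$-conjugate of $H$. Intersecting with these conjugates one at a time gives a chain $L=H_0\ge H_1\ge\cdots\ge H_s$, where $H_s\lhd G$ and $H_s<L$. We claim that
\begin{equation}\label{half}
e_n(H_{i-1}/H_i)\le\tfrac12e_1(H_{i-1}/H_i)
\end{equation}
for each $i$. Summing over $i$ will contradict \eqref{min}.

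Let $g$ be uniform on $H_{i-1}$, and let $\eta$ be the least error probability of a guess at $gH_i$ from $k$ observations. Multiplying the observations on the left by a known uniform element of $L$ shows that $\eta<\eta_0$. The same device, with an element of $H_{i-1}$, gives a guess whose error probability is $\eta$ for each value of $g$. The entropy of a law is at least one minus its largest atom, so
$$\eta\le e_k(H_{i-1}/H_i)\le e_1(H_{i-1}/H_i).$$
Split the last $3k$ observations into three blocks and make this guess from each. The event that at least two guesses are wrong is independent of $(g,X_1)$ and has probability at most $3\eta^2$. Outside this event, a majority vote determines $gH_i$. Conditioning on the event, we get
$$e_n(H_{i-1}/H_i)\le3\eta^2\log\frac{e}{3\eta^2}+3\eta^2e_1(H_{i-1}/H_i).$$
The first term is at most $\eta/4$ because $\eta<10^{-3}$ (it is zero if $\eta=0$). This proves \eqref{half}. Hence $X$ is $k$-diffuse on $L$.

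For thickness, fix a prime $p$ with $L'L^p\ne L$. Let $s$ be the minimum of $e_2(L/H)/\log|L:H|$ over $L'L^p\le H<L$. The function $e_2(L/H)-s\log|L:H|$ is non-negative and submodular on the subgroups between $L'L^p$ and $L$. So it has a least zero $L_1<L$, and $L_1\lhd G$. Put $V=L/L_1$ and $h=e_2(V)=s\log|V|$. By \eqref{min}, $h>0$ and $e_4(V)\ge(1-\tau)h$.

Let $g$ be uniform on $L$, let $z=gL_1$ and $\omega=(gX_1,gX_2)$, and let primes denote independent copies. Given $g'g^{-1}$, the pair $(\omega,\omega')$ amounts to four observations of $g$. Therefore
$$\HH(z-z'\mid\omega,\omega')=2h-\HH(z\mid z-z',\omega,\omega')\le2h-e_4(V)\le h+\tau h.$$
Lemma~\ref{pfr} and the definition of $s$ give a subspace $W$ with $s\log|V:W|\le h/2$ and $\log|W|\le3h/2$. Thus $\frac12\log|V|\le\log|W|\le\frac32s\log|V|$, and $s\ge1/3$.
\end{proof}

If $X$ is $1$-diffuse on $G$, then $\PP(X\notin H)\ge\eta_0$ for all $H<G$, since $gX_1H$ is a guess at $gH$. In particular,
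\begin{equation}\label{move}
X\text{ moves each point of a non-trivial transitive $G$-set with probability}\ge\eta_0.
\end{equation}
We now prove analogues of \eqref{move} for actions on simple groups and on modules.

\begin{lem}\label{almost}
There are absolute constants $k_0\ge1$ and $\alpha>0$ such that, if $G$ is almost simple with socle $S$ and $X$ is $k_0$-diffuse on $G$, then $\PP(|X^S|\ge|S|^\alpha)\ge\alpha$.
\end{lem}

\begin{proof}
Since $\PP(X\ne1)\ge\eta_0$, we may ignore finitely many $S$. Let $S=\mathsf A_n$. By \eqref{move}, with probability at least $\eta_0/2$ the permutation $X$ moves at least $\eta_0n/2$ points. It then has at most $(1-\eta_0/4)n$ cycles, so its centralizer has order at most $n^{(1-\eta_0/4)n}$. This suffices for large $n$.

Let $S$ be of Lie type, and let $b,c,m$ be as in Theorem~\ref{cfsg}. Each coset of $S$ contains at most $k(S)$ orbits under $S$-conjugation. So $G$ has at most $m^b$ such orbits, and those other than $\{1\}$ have size at least $m$. Hence
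\begin{equation}\label{few}
|\{w\in G:|w^S|\le a\}|\le a^{b+1}\quad\text{for all }a\ge1.
\end{equation}
Put $c_1=c/(32b+32)$ and $k_0=\lceil(b+2)/c_1\rceil$, and let $\alpha$ be sufficiently small. Let $\Sigma=\{w\in G:|w^S|<|S|^\alpha\}$, and suppose that $\PP(X\notin\Sigma)<\alpha$. Then $\Sigma\ne\{1\}$, so $m\le|S|^\alpha$. As $|S|\le m!$, we get $m\ge1/\alpha$. Moreover
$$k(S)|\Sigma|\le|S|^{(2b+1)\alpha}\le|S|^{1/4}.$$

Let $\pi$ be the law of $X$ conditioned on $\Sigma$, and define the class function
$$\beta(w)=\sum_{y\in G}\sqrt{\pi(y)\pi(wy)}.$$
This is the matrix coefficient of the unit vector $\sqrt\pi$ in the left regular representation of $G$. On $S$ we have $\beta=\sum_{\theta\in\Irr(S)}a_\theta\theta/\theta(1)$, where $a_\theta$ is the squared norm of the $\theta$-isotypic part of $\sqrt\pi$. The isotypic projection is convolution with a function of squared $\ell^2$-norm $\theta(1)^2/|S|$, and $\|\sqrt\pi\|_1^2\le|\Sigma|$. Thus $a_\theta\le\theta(1)^2|\Sigma|/|S|$, and the characters of degree at most $|S|^{1/4}$ have total weight at most $|S|^{-1/4}$. Theorem~\ref{cfsg}(iv), applied to the others, gives
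$$\beta(x)\le|S|^{-1/4}+|x^S|^{-c/4}\le2|x^S|^{-c/4}\qquad(x\in S).$$

Now let $1\ne w\in G$ and $a=|w^S|\ge1/\alpha$. For $s$ uniform on $S$, the commutator $[w,s]$ is uniform on a subset of $S$ of size $a$. By \eqref{few}, at most $a^{1/2}$ of its values have class size at most $a^{1/(2b+2)}$. Apply the Cauchy--Schwarz inequality to $\sqrt\pi$ and the average of its translates by the elements $w^s$. This gives
$$\beta(w)^2\le\EE_s\beta([w,s])\le a^{-1/2}+2a^{-4c_1}\le a^{-2c_1}.$$
Summing over $S$-orbits, we obtain $\sum_{w\ne1}\beta(w)^{k_0}\le m^b\cdot m^{-b-1}\le\alpha$.

Guess $g$ to be an element $h$ maximizing $\prod_{i\le k_0}\pi(h^{-1}gX_i)$. Given that all $X_i$ lie in $\Sigma$, Markov's inequality shows that $\prod_i\pi(wX_i)\ge\prod_i\pi(X_i)$ with probability at most $\beta(w)^{k_0}$. So the guess is wrong with probability at most $(k_0+1)\alpha<\eta_0$. This contradicts diffuseness for $H=1$.
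\end{proof}

For $M\lhd G$ and $x\in G$, put
$$T_x=(x^M)^{-1}x^M.$$
This is a symmetric normal subset of $M$ which contains $[x,y]$ for all $y\in M$. Hence, if $v\in T_x^j$ and $y\in M$, then $[v,y]\in T_x^{2j}$.

\begin{lem}\label{cover}
There is an absolute integer $r\ge2$ with the following property. Let $X$ be $k_0$-diffuse on $G$, and let $M\lhd G$ be a central product of quasisimple groups $M_i$ $(i\in I)$ permuted transitively by $G$. Write $M_J=\prod_{i\in J}M_i$. Then there are sets $J(x)\subseteq I$ such that $M_{J(x)}\subseteq T_x^r$ for all $x\in G$, and $\EE|J(X)|\gg|I|$.
\end{lem}

\begin{proof}
Suppose that $|I|>1$. Choose $J=J(x)$ with $J\cap J^x=\emptyset$, containing at least a third of the indices moved by $x$. Then $\EE|J(X)|\gg|I|$ by \eqref{move}. For $s,s'\in M_J$ we have $[x,s]=(s^{-1})^xs$, and the first factor centralizes $M_J$. Thus $[s,s']=[[x,s],s']\in T_x^2$, and Theorem~\ref{cfsg}(ii) applies.

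If $|I|=1$, let $S=M/\ZB(M)$ and apply Lemma~\ref{almost} to $G/\CB_G(S)$. With probability at least $\alpha$, the image of $T_X$ in $S$ has at least $|S|^\alpha$ elements. By Theorem~\ref{cfsg}(iii), $T_X^j$ then maps onto $S$ for some bounded $j$. So $T_X^{2j}$ contains all commutators of $M$, and we conclude as before. In the remaining cases take $J(x)=\emptyset$.
\end{proof}

\begin{prop}\label{rank}
If $X$ is $k_0$-diffuse on $G$ and $V$ is a non-trivial irreducible $\F_pG$-module, then $\EE\dim[V,X]\gg\dim V$.
\end{prop}

\begin{proof}
We may assume that $V$ is faithful. The function $\rk(x)=\dim[V,x]/\dim V$ is subadditive and invariant under conjugation and inversion. So $\rk([x,y])\le2\rk(x)$.

If some normal subgroup is not homogeneous on $V$, then $G$ permutes its homogeneous components transitively. In this case $\rk(x)$ is at least half the proportion of components moved by $x$, and we use \eqref{move}. So assume that all normal subgroups are homogeneous. Then each non-identity element of an abelian normal subgroup has $\rk=1$. This settles the case of abelian $G$. Otherwise let $M$ be minimal among the non-central normal subgroups of $G$.

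If $M'<M$, then $M'\le\ZB(G)$. Every $1\ne y\in M$ either lies in $\ZB(M)$ or has a non-trivial commutator with an element of $M$, so $\rk(y)\ge1/2$. Hence $\rk(x)\ge1/4$ whenever $x\notin\CB_G(M)$. This holds for $X$ with probability at least $\eta_0$.

If $M'=M$, then $M/(M\cap\ZB(G))$ is a non-abelian chief factor, and $M$ is as in Lemma~\ref{cover}. By homogeneity, no $M_i$ fixes a non-zero vector. As $M_i$ is $2$-generated, it has an element with $\rk\ge1/2$. So $\rk(x)\ge1/(4r)$ whenever $J(x)\ne\emptyset$, and $\PP(J(X)\ne\emptyset)\gg1$.
\end{proof}

\section{The nilpotent residual}

Throughout this section $X$ is a normal random element of $G$ with the same law as $X^{-1}$. Put $\Pi_j=X_1\cdots X_j$ and $f_j=f_{\Pi_j}$, with $G$ acting on itself by left multiplication. The function $f_j$ is conjugation-invariant, and it is non-increasing in $j$. For $M\lhd G$ we have
$$f_j(M)=\log|M|-\HH(\Pi_j\mid\Pi_jM).$$
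With $r$ as in Lemma~\ref{cover}, define
$$\ell(M)=f_1(M)-f_{2r}(M)\ge0.$$
If $N\le M$ is also normal in $G$, the chain rule gives
\begin{equation}\label{add}
f_j(M)=f_j(N)+f_j(M/N),\qquad\ell(M)=\ell(N)+\ell(M/N),
\end{equation}
where the last terms refer to the image of $X$ in $G/N$. In particular,
\begin{equation}\label{anyj}
f_1(N)\le f_j(N)+\ell(M)\qquad(j\le2r).
\end{equation}
Our aim is the following estimate.

\begin{prop}\label{bottom}
If $X$ is $4k_0$-diffuse on $G$, then $f_1(\gamma_\infty(G))\ll\ell(\gamma_\infty(G))$.
\end{prop}

We begin with two lower bounds for $\ell(M)$.

\begin{lem}\label{cheap}
Let $M\lhd G$.
\begin{enumerate}[\rm(i)]
\item If $W$ is a random subgroup, possibly dependent on $X$, with $W\subseteq T_X^r$, then $\EE f_{2r}(W)\le2r\,\ell(M)$.
\item Let $v\in G$ satisfy $[v,G]\le M$, let $\sigma=X_1X_2M$, and let $\Pi$ be an independent copy of $\Pi_2$. Then $\II(X_1;X_1vX_1^{-1}\Pi\mid\sigma)\le2\ell(M)$.
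\end{enumerate}
\end{lem}

\begin{proof}
For $j=1,2$ we have
\begin{equation}\label{step}
\begin{split}
\HH(\Pi_{j+1}\mid\Pi_jM)-\HH(X)&=\HH(\Pi_{j+1}\mid\Pi_jM,X_{j+1}M)-\HH(X\mid XM)\\
&\le f_1(M)-f_{j+1}(M)\le\ell(M).
\end{split}
\end{equation}

(i) Let $\kappa(x)$ be the maximum of $\II(y;yX)=\HH(yX)-\HH(X)$ over random elements $y$ of $x^M$ independent of $X$. By concavity and conjugation invariance, it is attained when $y$ is uniform. Given its $M$-class, $X_1$ is uniform on that class, and the class determines $X_1M$. So \eqref{step} gives $\EE\kappa(X_1)\le\ell(M)$.

Now fix $x$ and a subgroup $W\subseteq T_x^r$. Write a uniform $w\in W$ as $y_1^{-1}y_2\cdots y_{2r-1}^{-1}y_{2r}$, where each $y_i\in x^M$ is a function of $w$. Given $w$, the same word in the elements $y_iX_i$ has the law of $w\Pi_{2r}$. Hence $f_{2r}(W)\le\sum_i\II(y_i;y_iX_i)\le2r\kappa(x)$.

(ii) Put $\xi=(X_1,X_2)$, $O=X_1^vX_2X_3$ and $O'=X_1X_2X_4$. By \eqref{step}, $\II(\xi;O'\mid\sigma)\le\ell(M)$. The same bound holds for $O$, since replacing $X_1$ by $X_1^v$ changes neither the law of $\xi$ nor the value of $\sigma$. Therefore $\II(\xi;O,O'\mid\sigma)\le2\ell(M)$. Given $\xi$, the element $vOO'^{-1}$ has the law of $X_1vX_1^{-1}\Pi$.
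\end{proof}

The next lemma is used to handle central chief factors inside $\gamma_\infty(G)$. Its proof uses resampling in the manner of the entropic Balog--Szemer\'edi--Gowers theorem \cite{Ta}.

\begin{lem}\label{resample}
Let $\Gamma$ be a finite group with commuting left and right actions on a finite set. Let $t$ be a random element of this set such that $\gamma t$ and $t\gamma$ have the same law for each $\gamma\in\Gamma$. Let $P\lhd\Gamma$ be abelian, let $u$ be uniform on $P$, and let $Y_1,Y_2$ be random elements of $\Gamma$, with $t,u,Y_1,Y_2$ independent. Let $\tilde Y_1$ be a resample of $Y_1$ given $(u,Y_1uY_2)$, and put $y=\tilde Y_1^{-1}Y_1$. Then
$$\EE f_t([P,y])\le4\,\II(Y_1;Y_1t)+4\,\II(Y_2;Y_2t).$$
\end{lem}

\begin{proof}
The hypothesis on $t$ makes $f_t$ conjugation-invariant. Put $\xi=(Y_1,Y_2)$, $O=Y_1uY_2t$ and $\lambda=\II(\xi;O\mid u)$. For fixed $u$, the variable $O$ has the law of $Y_1tuY_2$. We have $\HH(Y_1tuY_2)-\HH(tuY_2)\le\II(Y_1;Y_1t)$ by data processing, and $\HH(tuY_2)=\HH(Y_2t)$. Hence
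$$\lambda\le\II(Y_1;Y_1t)+\II(Y_2;Y_2t).$$

Let $\tilde\xi=(\tilde Y_1,\tilde Y_2)$ be a resample of $\xi$ given $(u,Y_1uY_2)$. Then $t$ is independent of $(\xi,\tilde\xi,u)$. Next let $(\xi',t')$, with $\xi'=(Y_1',Y_2')$, be a resample of $(\xi,t)$ given $(u,O)$. The joint law is symmetric in $\xi$ and $\tilde\xi$, and $u$ is independent of $(\xi',t')$. With $\Xi=(\xi,\tilde\xi,\xi')$, we obtain
\begin{align}
\II(u;\xi,\xi',t')&=\II(u;\xi\mid\xi',t')\le\II(\xi;u,\xi',t')=\II(\xi;\xi',t'\mid u)\le\lambda,\label{i1}\\
\II(t;\Xi)&\le\II(t;\xi'\mid\xi,\tilde\xi,u)\le\II(O;\xi'\mid u)=\lambda.\label{i2}
\end{align}

Regard $P$ as a left $\Gamma$-module, written additively. The elements $Y_1Y_2$ and $\tilde Y_1\tilde Y_2$ act on $P$ as the same operator $a$. Put
$$E=a^{-1}(Y_1'-Y_1)P,\qquad\tilde E=a^{-1}(Y_1'-\tilde Y_1)P,\qquad E_0=a^{-1}(Y_1-\tilde Y_1)P.$$
Then $E_0\le E+\tilde E$, and $E_0$ is a conjugate of $[P,y]$. From $Y_1uY_2t=Y_1'uY_2't'$ we get
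$$t=Y_2^{-1}w^uY_2't',\qquad\text{where }w=Y_1^{-1}Y_1'.$$
Fix $(\xi,\xi',t')$. If $u$ were then uniform, the right side would have a law invariant under $Y_2^{-1}(w-1)P=E$. So data processing for relative entropy and \eqref{i1} give $f_t(E\mid\xi,\xi',t')\le\lambda$.

By Lemma~\ref{def}(ii) we deduce that $f_t(E\mid\xi,\xi')\le\lambda$, and then, using \eqref{i2}, that $f_t(E\mid\Xi)\le2\lambda$. By symmetry $f_t(\tilde E\mid\Xi)\le2\lambda$. Both parts of Lemma~\ref{def} now give
$$f_t(E_0\mid\xi,\tilde\xi)\le f_t(E_0\mid\Xi)\le4\lambda.$$
As $t$ is independent of $(\xi,\tilde\xi)$, the left side equals $\EE f_t([P,y])$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bottom}]
Assume that $\gamma_\infty(G)\ne1$. Let $M\le\gamma_\infty(G)$ be minimal among the non-trivial normal subgroups of $G$ with $[M,G]=M$. By \eqref{add} and induction on $|G|$, it suffices to prove
\begin{equation}\label{local}
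f_1(M)\ll\ell(M).
\end{equation}
By minimality, each normal subgroup of $G$ properly contained in $M$ lies in the hypercentre $\ZB_\infty(G)$. So $Z=M\cap\ZB_\infty(G)$ is the largest such subgroup, and $U=M/Z$ is a non-central chief factor. Since $\gamma_\infty(G)$ centralizes $\ZB_\infty(G)$, we have $Z\le\ZB(M)$.

If $U$ is non-abelian, then $M$ is perfect, and so it is as in Lemma~\ref{cover}. The function $J\mapsto f_{2r}(M_J)$ is submodular by Lemma~\ref{def}(i). Lemmas \ref{HN}, \ref{cover} and \ref{cheap}(i) give
$$f_{2r}(M)\ll\EE f_{2r}(M_{J(X)})\ll\ell(M),$$
and \eqref{local} follows.

From now on $U$ is an elementary abelian $p$-group. Then $M$ is nilpotent, and by minimality it is a $p$-group. Let $R=\mathbf O^p(G)$. This group contains $M$, and it centralizes the hypercentral $p$-group $Z$. Put $Q=\CB_R(U)$, so that $M\le Q\lhd G$.

The $R$-module $U$ is multiplicity-free. Indeed, the number of irreducible $R$-submodules of a homogeneous component is $1$ modulo $p$. The stabilizer of the component permutes them through a $p$-group, so it fixes one of them, and by Clifford's theorem this is the whole component. Thus $U=\bigoplus_{i\in I}U_i$, where the $U_i$ are non-isomorphic irreducible $R$-modules permuted transitively by $G$. Write $U_J=\bigoplus_{i\in J}U_i$. An element $v\in U$ generates the $R$-module $U_{\supp v}$.

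Let $D$ be $M$ or $Q$. Since $D$ centralizes $U$ and $Z$, commutation defines a map $U\times D\to Z$ which is a homomorphism in each variable. As $R$ centralizes $Z$, the set $\{v'\in U:[v',D]\le[v,D]\}$ is an $R$-submodule. Hence $[v,D]=[U_{\supp v},D]$. Applying Lemma~\ref{HN} to $J\mapsto f_j([U_J,D])$, we find that every random $v\in U$ satisfies
\begin{equation}\label{supp}
\EE f_j([v,D])\ge\frac{\EE|\supp v|}{|I|}\,f_j([M,D]).
\end{equation}

We treat in turn the factors of the series $1\le M'\le[M,Q]\le M$. Passing to the quotient by $M'$ or by $[M,Q]$ preserves the situation above and does not increase $\ell(M)$. So, by \eqref{add} and \eqref{anyj}, the following three steps prove \eqref{local}.

\smallskip
(a) \emph{We have $f_{2r}(M')\ll\ell(M)$.}
Let $v=[X,y]$ with $y$ uniform on $M$. Given $X$, the image of $v$ in $U$ is uniform on $[U,X]$. This subspace projects non-trivially to at least $|I|\dim[U,X]/\dim U$ of the $U_i$, and each such index lies in $\supp v$ with probability at least $1/2$. By Proposition~\ref{rank}, $\EE|\supp v|\gg|I|$. The subgroup $[v,M]$ is contained in $T_X^2$, so the claim follows from \eqref{supp} and Lemma~\ref{cheap}(i).

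\smallskip
(b) \emph{If $M$ is abelian, then $f_2([M,Q])\ll\ell(M)$.}
Let $\Gamma=G/\CB_G(M)$, and let $P$ be the image of $Q$ in $\Gamma$. Then $P$ embeds in $\mathrm{Hom}(U,Z)$ as a $G$-module. All $G$-composition factors of $Z$ are trivial, so all those of $P$ are isomorphic to the dual $U^*$.

Let $\Omega$ be the set of orbits of $\CB_G(M)$ acting on $G$ by conjugation, and write $\langle\!\langle x\rangle\!\rangle$ for the orbit of $x$. Let $\Gamma$ act on $M\times\Omega$ by $\gamma(v,o)=(v,\gamma o\gamma^{-1})$ and $(v,o)\gamma=(v^\gamma,o)$. With $v$ uniform on $M$ and $\Pi$ a copy of $\Pi_2$, the variable $t=(v,\langle\!\langle v\Pi\rangle\!\rangle)$ satisfies the hypothesis of Lemma~\ref{resample}. For each $x\in M$ the law of $x\Pi$ is invariant under conjugation by $\CB_G(M)$, so passing to orbits loses no information. Thus, for any independent random $Y\in\Gamma$,
\begin{equation}\label{chan}
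\II(Y;Yt)=\II(Y;YvY^{-1}\Pi\mid v).
\end{equation}
Taking $Y$ uniform on $P$ and using \eqref{supp}, we get
\begin{equation}\label{ftP}
f_t(P)=\EE f_2([v,Q])\ge\tfrac12f_2([M,Q]).
\end{equation}

Let $Y_1,Y_2$ be the images of $X_1,X_3$ in $\Gamma$. Apply Lemma~\ref{resample} conditionally on the cosets $X_1X_2M$ and $X_3X_4M$, and then average. By \eqref{chan} and Lemma~\ref{cheap}(ii), the resulting variable $y$ satisfies
\begin{equation}\label{sixteen}
\EE f_t([P,y])\le16\,\ell(M).
\end{equation}

We claim that $y$ is $k_0$-diffuse on $\Gamma$. Conjugating $(X_3,X_4)$ by a lift of $u$ shows that the law of $y$ given $u$ does not depend on $u$. So we may take $u=1$, and it is then clear that $y$ is normal. The elements
$$X_1g,\qquad X_2^{-1}g,\qquad X_3^{-1}g,\qquad X_3X_4X_3^{-1}g$$
are four observations of $g$ with independent noises distributed as $X$. They determine $X_1X_2$, $X_3X_4$ and $X_1X_3$. From these we can draw $\tilde Y_1$, and then form $\tilde Y_1^{-1}Y_1\bar g=y\bar g$, where $\bar g$ is the image of $g$ in $\Gamma$ and $y$ is independent of $g$. So four observations with noise $X$ yield one observation with noise $y$. As $X$ is $4k_0$-diffuse, the claim follows.

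Proposition~\ref{rank} therefore applies to $y$ and each composition factor of $P$. It gives $\EE\log|[P/W,y]|\gg\log|P/W|$ for every submodule $W$. By Lemma~\ref{HN}, $f_t(P)\ll\EE f_t([P,y])$. Together with \eqref{ftP} and \eqref{sixteen}, this proves (b).

\smallskip
(c) \emph{If $[M,Q]=1$, then $f_{2r}(M)\ll\ell(M)$.}
We first show that $|Z|\le|U|$. The image of $R$ in $\Gamma=G/\CB_G(M)$ acts faithfully on $U$. It is non-trivial, because a $p$-group has no non-trivial irreducible module over $\F_p$. Let $B$ be a minimal normal subgroup of $\Gamma$ inside this image. Then $[M,B]\not\le Z$, so $[M,B]=M$, and $B$ has no non-zero fixed point on the dual group $\hat M$. As $B$ centralizes $Z$, the exact sequence $0\to U^*\to\hat M\to\hat Z\to0$ embeds $\hat Z$ in $H^1(B,U^*)$.

The $B$-module $U^*$ is a direct sum of non-trivial irreducible modules $W$. For each $W$, some simple (possibly cyclic) direct factor $S$ of $B$ acts without non-zero fixed points. By inflation--restriction, $H^1(B,W)$ embeds in $H^1(S,W)$. The latter has order at most $|W|^2/|W|$, since $S$ is $2$-generated. Hence $|Z|\le|U|$.

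Every proper $G$-submodule $W$ of $M$ lies in $Z$. So Proposition~\ref{rank} gives
$$\EE\log|[M,X]W/W|\ge\EE\log|[U,X]|\gg\log|U|\ge\tfrac12\log|M|.$$
As $M$ is abelian, $[M,X]\subseteq T_X$. Lemmas \ref{HN} and \ref{cheap}(i) now give $f_{2r}(M)\ll\EE f_{2r}([M,X])\ll\ell(M)$.
\end{proof}

For thick variables we can continue up to the derived subgroup.

\begin{prop}\label{derived}
Suppose that $X$ is $4k_0$-diffuse and thick on $G$, and that the abelian composition factors of $G$ have order at most $p_0$. Then $f_1(G')\ll_{p_0}\ell(G')$.
\end{prop}

\begin{proof}
By Proposition~\ref{bottom} and \eqref{add}, we may assume that $G$ is nilpotent and non-abelian. By induction it suffices to find a normal subgroup $1\ne M\le G'$ with $f_1(M)\ll_{p_0}\ell(M)$. Choose $v$ in the second centre of $G$, of prime order $p$ modulo $\ZB(G)$. Then $\varphi(x)=v^{-1}xvx^{-1}$ is a homomorphism from $G$ onto the central elementary abelian $p$-group $M=[v,G]\ne1$. We write $M$ additively.

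In the notation of Lemma~\ref{cheap}(ii), write $\Pi=zs$, with $z\in M$ and $s$ in a fixed transversal of $M$. Put $\zeta=\varphi(X_1)+z$ and $\omega=(\sigma,s)$. That lemma gives
$$\HH(z\mid s)\le\HH(\zeta\mid\omega)\le\HH(z\mid s)+2\ell(M).$$
Let primes denote independent copies. By data processing, adding $\varphi(X_1)$ and then $\varphi(X_1')$ to $z+z'$ increases the conditional entropy by at most $2\ell(M)$ each time. Also
$$\HH(z+z'\mid s,s')\le\HH(\Pi_4\mid\Pi_4M)\le\HH(z\mid s)+\ell(M).$$
So Lemma~\ref{pfr} applies to $(\zeta,\omega)$ with $\delta=5\ell(M)$. Let $W$ be the subspace it provides. Thickness, applied to the observations $X_1g$ and $X_2^{-1}g$, gives
$$\tfrac13\log|M:W|\le\HH(\varphi(X_1)\bmod W\mid X_1X_2)\le\HH(\zeta\bmod W\mid\omega)\le C_p\delta.$$
Hence $\log|M|\le\HH(\zeta\mid\omega)+4C_p\delta$. It follows that $f_2(M)=\log|M|-\HH(z\mid s)\ll_{p_0}\ell(M)$, and \eqref{anyj} completes the proof.
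\end{proof}

\section{Proofs of Theorems \ref{sets} and \ref{abelian}}

\begin{proof}[Proof of Theorem \ref{sets}]
Let $X$ be uniform on $A$, and let $L$ be given by Proposition~\ref{top} with $k=4k_0$ and $\tau=1/2$. The observations $gX_1,\ldots,gX_n$ are determined by the first of them and the elements $X_1^{-1}X_i\in A^{-1}A$. By Lemma~\ref{plun},
$$e_n(G)\ge n\log|A|-(n-1)\log|A^{-1}A|\ge e_1(G)-2(n-1)\log K.$$
Therefore $\HH(XL)\ll\log K$, and some coset $xL$ contains at least $K^{-O(1)}|A|$ elements of $A$. Since $|AL/L|\cdot|A\cap xL|\le|A^2|$, the set $A$ meets at most $K^{O(1)}$ cosets of $L$.

Let $\tilde X$ be a resample of $X$ given $XL$, and put $Y=X\tilde X^{-1}$. This is a normal random element of $L$ with the same law as its inverse, and it takes values in $AA^{-1}$. An observation $gX$ of $g\in L$ reveals $XL$, so it can be turned into an observation $gY$. Hence $Y$ is $4k_0$-diffuse on $L$.

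We apply Section 5 to the group $L$ and the variable $Y$. We have $\HH(Y)\ge\HH(X\mid XL)=\log|A|-\HH(XL)$, so Lemma~\ref{plun} gives
$$\ell(L)=\HH(Y_1\cdots Y_{2r})-\HH(Y)\le4r\log K+\HH(XL)\ll\log K.$$
Let $N=\gamma_\infty(L)$. Then $N\lhd G$ and $L/N$ is nilpotent. By Proposition~\ref{bottom} and \eqref{add},
$$\log|N|-\HH(Y\mid YN)\ll\ell(L)\ll\log K.$$
So some coset $xN$ contains at least $K^{-O(1)}|N|$ elements of $AA^{-1}$. Finally,
$$|AN/N|\cdot|AA^{-1}\cap xN|\le|A^2A^{-1}|\le K^3|A|,$$
which gives $|AN|\le K^{O(1)}|A|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Repeat the preceding proof with $\tau=\tau(p_0)$ so small that $\tau C_p\le1/2$ for all primes $p\le p_0$. Then $X$ is thick on $L$, and by data processing so is $Y$. Take $N=L'$, and use Proposition~\ref{derived} in place of Proposition~\ref{bottom}. This proves the statement for normal subsets. The deduction of Theorem~\ref{main} in Section 3 either keeps the same $N$ and $L$ or takes $N=L$, so the statement for characters follows.
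\end{proof}

\end{document}
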